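\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\be}{\mathbf e}

\title{Low-Rank Values of Noncommutative Polynomials\\ and the Freiheitssatz in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
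\maketitle

\begin{abstract}
We prove Makar-Limanov's conjecture on low-rank values: in characteristic zero, every nonconstant noncommutative polynomial $f$ takes a value of rank $o(n)$ on $n\times n$ matrices. Over an algebraically closed field we prove more. Every $n\times n$ matrix lies within rank $o(n)$ of a value of $f$, uniformly in the matrix.

Our matrices are transition matrices of weighted automata. Some transitions advance a bounded distance. The others reset to earlier states, and their labels are chosen to cancel unwanted paths. Arvind and Joglekar used similar resets to remove a nonhomogeneous cofactor. Our cancellation holds from almost every starting state at once. When the leading multilinear form of $f$ is irreducible, scalar labels suffice, and the error has rank less than $\deg f$ in every characteristic. For general $f$, we find the labels by Newton's method in a deformed power series ring built from symmetric functions.

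The results also hold in characteristic $p$ when some variable has positive degree less than $p$ in $f$. The same construction proves the Freiheitssatz for associative algebras whenever the characteristic exceeds the degree of the relator in the distinguished variable. We do not settle either problem in the remaining small characteristics.
\end{abstract}
\newpage

\section{Introduction}

Let $f$ be a nonconstant polynomial in noncommuting variables over a field $\F$. We study how close the equation $f=0$ comes to having a solution in matrices. An exact solution need not exist: in characteristic zero, every value of $xy-yx-1$ has nonzero trace. This polynomial nevertheless has values of rank one in every dimension. Makar-Limanov's conjecture says that approximate solutions always exist, in the sense that the least rank of a value of $f$ on $n\times n$ matrices is $o(n)$. Rowen and Vishne~\cite{RV25} discuss the problem and obtain partial results, including the homogeneous case. For a nonhomogeneous polynomial, the contributions of words of different lengths must all cancel together.

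The infinite-dimensional counterpart is the Freiheitssatz. It asserts that a single relation involving a variable $y$ imposes no relation on the other variables. Magnus proved it for groups~\cite{Mag30}. For associative algebras the question goes back to Cohn~\cite{Coh74}, and Makar-Limanov answered it in characteristic zero~\cite{ML85}. The positive-characteristic case is recorded as open in~\cite{MLU11}.

The automaton of Section~\ref{sec:scalar} adapts one from algebraic complexity. Arvind and Joglekar~\cite{AJ26} recover $g$ from a product $gh$ with a weighted automaton. It advances along a longest word of $h$, and it has reset transitions whose labels cancel the contributions of the shorter words. Their paper concerns circuit size and does not consider either problem above. We use advancing and reset transitions to construct matrices on which a given polynomial almost vanishes.

\subsection{Main results}

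Let $X=\{x_1,\ldots,x_s\}$ and let $y$ be a further variable. For $f\in\F\langle X,y\rangle$, write $\deg_y f$ for the largest number of occurrences of $y$ in a word of $f$. We call $f$ \emph{tame} if $\deg_y f\ge1$ and the characteristic of $\F$ is either zero or greater than $\deg_y f$. In characteristic zero, every nonconstant polynomial is tame after its variables are renamed.

\begin{theorem}[Values are dense in rank]\label{thm:dense}
Let $\F$ be algebraically closed, and let $f\in\F\langle X,y\rangle$ be tame. For every $\eps>0$ there is an $n_0$ with the following property. For all $n\ge n_0$ and all $B\in M_n(\F)$, some tuple $A\in M_n(\F)^{s+1}$ satisfies
\[
 \rank\bigl(f(A)-B\bigr)\le\eps n .
\]
\end{theorem}

The case $B=0$ is Makar-Limanov's conjecture. Corollary~\ref{cor:anyfield} extends this case to fields that are not algebraically closed.

\begin{theorem}[Freiheitssatz]\label{thm:frei}
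Let $\F$ be any field, and let $f\in\F\langle X,y\rangle$ be tame. There is an $\F$-algebra homomorphism from $\F\langle X,y\rangle$ to a skew field that sends $f$ to zero and is injective on $\F\langle X\rangle$. In particular, the two-sided ideal generated by $f$ meets $\F\langle X\rangle$ only in $0$.
\end{theorem}

Theorem~\ref{thm:frei} is known in characteristic zero~\cite{ML85}. Its new content is the case of characteristic $p>\deg_y f$. There is no restriction on the degree in the other variables.

For one class of polynomials we obtain a bounded error in every characteristic. If $f\in\F\langle X\rangle$ has degree $D$, its \emph{leading form} is the commutative multilinear polynomial
\[
 \omega(a_1,\ldots,a_D)=\sum_{z_1,\ldots,z_D\in X}[z_1\cdots z_D]f\;\,a_{1,z_1}\cdots a_{D,z_D},
 \qquad a_1,\ldots,a_D\in\F^X .
\]
Here $[w]f$ denotes the coefficient of the word $w$.

\begin{theorem}[Bounded error]\label{thm:bounded}
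Let $\F$ be algebraically closed, of any characteristic. Suppose $f\in\F\langle X\rangle$ has degree $D\ge2$ and an irreducible leading form. For every $n$ and every $B\in M_n(\F)$, some tuple $A\in M_n(\F)^s$ satisfies $\rank(f(A)-B)\le D-1$.
\end{theorem}

The example $f=x_1x_2-x_2x_1$, $B=I$ shows that this bound can be attained.

\subsection{The idea of the proof}

Arrange the states of an automaton on a line. Each letter may advance one step or reset to any state that is not further ahead. From state $i$, a word of length at most $D$ can leave state $i+D-1$ only after $D-1$ advancing steps. The reset labels at that state therefore enter row $i$ of $f(A)$ linearly. If their coefficient is nonzero, they can cancel all the other paths from $i$. Treating the rows in order proves Theorem~\ref{thm:bounded}.

For a polynomial such as $(xy-yx)^2-x$, that coefficient is forced to vanish in some rows. The labels then satisfy nonlinear equations, and different subexpressions must advance at different speeds. We handle this by recording the length of a reset in a central variable $t$. All the labels for the letter $y$ are encoded in one Laurent series in $t$. Composition of transitions becomes a product on series that is commutative to lowest order. Cancelling the leading surviving paths then amounts to one commutative equation, which we solve in a field extension.

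The speeds need to be refined only finitely often, because each refinement lowers a multiplicity. The resulting automaton is infinite, but its number of states grows subexponentially. We can therefore truncate it so that only a small fraction of the states lie near the boundary. The error in the truncated automaton has correspondingly small rank.

\subsection{Relation to earlier work}

For Theorem~\ref{thm:bounded}, we take from~\cite{AJ26} the principle of advancing along the top degree and cancelling the rest with resets. We do not invoke its theorems. There the reset labels have a closed form, and every run of the erasing part starts at one state. Here the labels are found recursively, since the cancellation must hold from almost all states.

Solving a noncommutative equation term by term in a skew field of series is Makar-Limanov's method~\cite{ML85}; see also~\cite{Kol00}. The reduction of a Freiheitssatz to a differential equation also appears in~\cite{MLU11}. These arguments are in characteristic zero. Our series have exponents in a discrete group, which permits the passage to finite matrices. Our product has no factorials in its denominators, which permits positive characteristic.

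The product is an instance of twisting by a Hopf algebra action~\cite{GZ98}. It is analogous to the Moyal product, and its representation is the usual Fock representation by symmetric functions. Lemma~\ref{lem:root} adapts the argument with leaders and separants from differential algebra~\cite{Kol73}. Lemma~\ref{lem:newton} adapts the Newton--Puiseux method. The truncation is a F\o lner argument.

For general $f$, Rowen and Vishne~\cite{RV25} construct triangular values in which all but boundedly many diagonal entries are prescribed. A triangular matrix with zero diagonal can still have rank $n-1$, so this does not bound the rank. For graded relators, the Freiheitssatz is treated in~\cite{Hed87}. To our knowledge, Theorem~\ref{thm:dense} and the positive-characteristic case of Theorem~\ref{thm:frei} are new.

\section{Ranks and symmetric functions}\label{sec:prelim}

Fix $f$, and suppose for the moment that $\F$ is algebraically closed. For $B\in M_n(\F)$, define
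\[
 \delta(B)=\min_A\ \rank\bigl(f(A)-B\bigr),
\]
where $A$ ranges over tuples of $n\times n$ matrices over $\F$. This number is invariant under similarity and satisfies
\begin{equation}\label{eq:delta}
 \delta(B)\le n,\qquad
 \delta(B\oplus B')\le\delta(B)+\delta(B'),\qquad
 \delta(B)\le\delta(B')+\rank(B-B').
\end{equation}
A bound on $\rank(f(A)-B)$ is a system of polynomial equations over $\F$ in the entries of $A$. By the Nullstellensatz, allowing these entries to lie in an extension field does not change $\delta(B)$. We write $J_k(\alpha)$ for the Jordan block of size $k$ with eigenvalue $\alpha$.

\paragraph{Symmetric functions.}
The following facts hold over $\Z$, and hence over every field $\F$; see~\cite[Chapter~I, Sections 2 and 4, and Section 5, Example 25]{Mac95}. The ring of symmetric functions is $\Lambda=\F[h_1,h_2,\ldots]$, where $h_k$ has weight $k$ and $h_0=1$. It is a graded, commutative and cocommutative Hopf algebra with
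\[
 \Delta h_k=\sum_{i=0}^k h_i\otimes h_{k-i}.
\]
It has homogeneous bases $h_\lambda=\prod_i h_{\lambda_i}$ and $m_\lambda$, indexed by partitions $\lambda$ and of weight $|\lambda|$. A symmetric bilinear form makes these bases dual and makes $\Delta$ adjoint to multiplication.

Pairing with dual bases gives two identities, each valid weight by weight:
\begin{align}
 \sum_\lambda h_\lambda\otimes\Delta m_\lambda
   &=\sum_{\kappa,\eta}h_\kappa h_\eta\otimes m_\kappa\otimes m_\eta,\label{eq:dual1}\\
 \sum_\lambda\Delta h_\lambda\otimes m_\lambda
   &=\sum_{\eta,\nu}h_\eta\otimes h_\nu\otimes m_\eta m_\nu.\label{eq:dual2}
\end{align}
Let $g^\perp$ be the adjoint of multiplication by $g\in\Lambda$. Write $\Delta g=\sum g_{(1)}\otimes g_{(2)}$. Adjointness gives
\begin{equation}\label{eq:perp}
 (g_1g_2)^\perp=g_1^\perp g_2^\perp,\qquad
 g^\perp(ab)=\sum\bigl(g_{(1)}^\perp a\bigr)\bigl(g_{(2)}^\perp b\bigr).
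\end{equation}

Let $\Pi(r)$ count the partitions of weight at most $r$. The series $\sum_r\Pi(r)z^r=(1-z)^{-1}\prod_{i\ge1}(1-z^i)^{-1}$ converges for $|z|<1$. Hence, for all $\ell,M\ge1$, some $r$ satisfies
\begin{equation}\label{eq:folner}
 \Pi(r+2\ell)\le(1+1/M)\,\Pi(r).
\end{equation}
Otherwise $\Pi$ would grow exponentially.

\section{An automaton that cancels the shorter words}\label{sec:scalar}

Let $\F$ be algebraically closed, and let $f\in\F\langle X\rangle$ have degree $D\ge2$ and leading form $\omega$. Theorem~\ref{thm:bounded} is trivial for $n<D$, so assume $n\ge D$.

\subsection{States and labels}

The automaton has states $1,\ldots,n$, with coordinate row vectors $\be_1,\ldots,\be_n$. Put $\be_{n+1}=0$. For each letter $x$ it has the following transitions.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c}
Transition & Kind & Label\\ \hline
$j\longrightarrow j+1$ & advance & $a_{j,x}$\\
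$j\longrightarrow j'$, where $j'\le j$ & reset & the $j'$-th entry of $r_{j,x}$
\end{tabular}
\end{center}
Its transition matrices are thus given by
\[
 \be_jA_x=a_{j,x}\be_{j+1}+r_{j,x},\qquad r_{j,x}\in\operatorname{span}(\be_1,\ldots,\be_j).
\]
Row $i$ of $f(A)$ is a sum over the paths starting at $i$. A path contributes the product of its labels, multiplied by the coefficient in $f$ of the word it reads.

For $1\le i\le n-D+1$, define the linear form $\ell_i=\omega(a_i,\ldots,a_{i+D-2},\,\cdot\,)$, with coefficients $\ell_{i,x}$. Call the advancing labels $a_1,\ldots,a_n\in\F^X$ \emph{admissible} if, for each such $i$,
\[
 \ell_i\ne0\qquad\text{and}\qquad\ell_i(a_{i+D-1})=0 .
\]

\begin{lemma}\label{lem:admissible}
If $\omega$ is irreducible, then admissible labels exist for every $n\ge D$.
\end{lemma}
\begin{proof}
The zero set $\Sigma\subseteq(\F^X)^D$ of $\omega$ is irreducible. Let $\pi,\pi':\Sigma\to(\F^X)^{D-1}$ delete the last and the first vector, respectively. Both maps are surjective, since the deleted vector may be zero.

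Let $U_0$ be the nonempty open set of tuples $(b_1,\ldots,b_{D-1})$ with $\omega(b_1,\ldots,b_{D-1},\,\cdot\,)\ne0$. Put $U_{k+1}=U_0\cap\pi(\pi'^{-1}(U_k))$. If $U_k$ contains a nonempty open set, then so does $\pi'^{-1}(U_k)$. That open set is dense in $\Sigma$, so its image under $\pi$ is dense and constructible. Thus every $U_k$ contains a nonempty open set. By definition, a point of $U_{n-D+1}$ extends, one vector at a time, to an admissible sequence of length $n$.
\end{proof}

\subsection{The cancellation proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By similarity, assume that $B$ is lower triangular. Choose admissible advancing labels, and put $r_{j,x}=0$ for $j<D$. We define the remaining resets in increasing order of $j$.

Fix $1\le i\le n-D+1$ and put $j=i+D-1$. Consider a path of length at most $D$ starting at $i$. If it uses a transition out of $j$, then it has first advanced $D-1$ times, and it reads a word of length exactly $D$. These paths together contribute
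\[
 \sum_x\ell_{i,x}\,\be_jA_x
 =\ell_i(a_j)\be_{j+1}+\sum_x\ell_{i,x}r_{j,x}
 =\sum_x\ell_{i,x}r_{j,x}.
\]
Every other path uses only transitions out of states smaller than $j$. Their total contribution $z_i$ is already determined and lies in $\operatorname{span}(\be_1,\ldots,\be_j)$.

Choose a letter $x$ with $\ell_{i,x}\ne0$, and set
\[
 r_{j,x}=(\be_iB-z_i)/\ell_{i,x}.
\]
Set the resets at $j$ for the other letters to zero. Then $\be_if(A)=\be_iB$, and later choices do not affect this row. Only the last $D-1$ rows of $f(A)-B$ can be nonzero.
\end{proof}

\begin{remark}[Repeated factors]
For $f=y^2-x$, admissibility would require $a_{i,y}\ne0$ and $a_{i+1,y}=0$ for consecutive values of $i$, which is impossible. The remedy in this example is to let $x$ advance twice as fast as $y$. The next two sections find the speeds and the labels for every tame polynomial.
\end{remark}

\section{Labels in a ring with operators}\label{sec:calculus}

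In this section and the next, $\F$ is an arbitrary field.

\subsection{Rings with operators}

Put $H=\Lambda\otimes\Lambda$, and write $g'=g\otimes1$ and $g''=1\otimes g$. Thus $H$ is a polynomial ring, with monomial basis $\Theta=\{h'_\nu h''_\lambda\}$. It is a graded Hopf algebra whose weight-zero part is $\F$.

An \emph{$H$-ring} is a commutative $\F$-algebra $K$ with an $H$-module structure such that operators of positive weight annihilate $1$ and
\[
 \theta(ab)=\sum\bigl(\theta_{(1)}a\bigr)\bigl(\theta_{(2)}b\bigr)\qquad(\theta\in H).
\]
An \emph{$H$-field} is an $H$-ring that is a field. Extensions are required to respect the action.

Let $\F\{X\}$ be the symmetric algebra of the free $H$-module on $X$. It is an $H$-ring, and it is the polynomial ring in the symbols $\theta x_i$, for $\theta\in\Theta$. For an $H$-ring $K$, put $K\{u\}=K\otimes_\F\F\{u\}$. Degrees in $K\{u\}$ are total degrees in the symbols $\theta u$, and $H$ preserves each homogeneous component. If $c$ lies in an extension of $K$, then $Q(c)$ denotes the result of the substitution $\theta u\mapsto\theta c$ in $Q\in K\{u\}$. This substitution commutes with $H$.

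\begin{lemma}\label{lem:localize}
If an $H$-ring $K$ is a domain, its action extends to every localization $K'$ of $K$.
\end{lemma}
\begin{proof}
The map sending $a$ to the function $\theta\mapsto\theta a$ is a ring homomorphism from $K$ to the convolution algebra $\Hom_\F(H,K')$. An element of this algebra is invertible whenever its value at $1$ is invertible, by induction on weight. The homomorphism therefore extends to $K'$, and this defines $\theta a$ for $a\in K'$.

For the module axiom, send $a$ to the functions $\theta_1\otimes\theta_2\mapsto\theta_1(\theta_2a)$ and $\theta_1\otimes\theta_2\mapsto(\theta_1\theta_2)a$. These are two ring homomorphisms $K'\to\Hom_\F(H\otimes H,K')$. They agree on $K$, so they agree on $K'$.
\end{proof}

\subsection{The product and its transition operators}

Fix an integer $e\ge1$ and a variable $t$, and put $\hbar=t^e$. For an $H$-ring $K$, let $H$ act on the coefficients of series in $K((t))$. Define
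\begin{equation}\label{eq:star}
 a\star b=\sum_\kappa\hbar^{|\kappa|}\,(h''_\kappa a)(m'_\kappa b),\qquad a,b\in K((t)).
\end{equation}
The sum converges $t$-adically, and the term of the empty partition is $ab$. The product is $\F((t))$-bilinear and has identity $1$.

Let $V_K$ be the ring of all formal sums $\sum c_{j,\lambda}t^jm_\lambda$, with $j\ge0$ and $c_{j,\lambda}\in K$. The monomials $t^jm_\lambda$ will be our states. The \emph{level} of such a state is $2j+e|\lambda|$. For $a\in K$, put
\begin{equation}\label{eq:rho}
 \tau(a)=\sum_\nu(h'_\nu a)\,m_\nu\in V_K,\qquad
 \rho(a)=\sum_\lambda\hbar^{|\lambda|}\,\tau(h''_\lambda a)\,m_\lambda^\perp .
\end{equation}
In the second formula, $\tau(h''_\lambda a)$ acts by multiplication. Thus $\rho(a)$ is a $K[[t]]$-linear operator on $V_K$. Its term indexed by $\nu$ and $\lambda$ raises the level by $e(|\nu|+|\lambda|)$, so the infinite sums are well defined. Extend $\rho$ to $K[[t]]$ by $\rho(\sum_ja_jt^j)=\sum_jt^j\rho(a_j)$.

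\begin{lemma}[Composition of transitions]\label{lem:star}
For $a,b\in K[[t]]$, we have $\rho(a)\rho(b)=\rho(a\star b)$. The product $\star$ is associative on $K((t))$. If $K$ is a field, it makes $K((t))$ a skew field.
\end{lemma}
\begin{proof}
It suffices to prove the first assertion for $a,b\in K$. By~\eqref{eq:dual2}, the map $\tau$ is a ring homomorphism. The pairing of $\tau(b)$ with $c\in\Lambda$ is $c'b$. Hence $g^\perp$ sends the element $\tau(b)$ to $\tau(g'b)$. Together with~\eqref{eq:perp}, this gives the operator identity
\[
 g^\perp\circ\tau(b)=\sum\tau\bigl(g'_{(1)}b\bigr)\circ g_{(2)}^\perp .
\]
Apply it with $g=m_\lambda$, and then use~\eqref{eq:dual1}:
\begin{align*}
 \rho(a)\rho(b)
 &=\sum_{\lambda,\nu}\hbar^{|\lambda|+|\nu|}\,
   \tau(h''_\lambda a)\circ m_\lambda^\perp\circ\tau(h''_\nu b)\circ m_\nu^\perp\\
 &=\sum_{\kappa,\eta,\nu}\hbar^{|\kappa|+|\eta|+|\nu|}\,
   \tau\bigl((h''_\eta h''_\kappa a)(h''_\nu m'_\kappa b)\bigr)\circ(m_\eta m_\nu)^\perp .
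\end{align*}
Fix $\kappa$. By~\eqref{eq:dual2} and the product rule in $K$, the sum over $\eta$ and $\nu$ equals $\hbar^{|\kappa|}\rho\bigl((h''_\kappa a)(m'_\kappa b)\bigr)$. Summing over $\kappa$ gives $\rho(a\star b)$.

For $a\in K[[t]]$, the weight-zero part of $\rho(a)1$ is $a$. So $\rho$ is injective, and $\star$ is associative on $K[[t]]$. Multiplying by powers of $t$ extends associativity to $K((t))$.

Finally, suppose $K$ is a field and $a$ has lowest term $a_jt^j\ne0$. Its $\star$-product with $a_j^{-1}t^{-j}$, in either order, lies in $1+tK[[t]]$. Such an element is invertible by the geometric series.
\end{proof}

We write $g^\star(\cdots)$ for the value of a noncommutative polynomial $g$ computed with the product $\star$.

\subsection{Generic labels satisfy no identity}

\begin{lemma}\label{lem:free}
If $g\in\F\langle X\rangle$ is nonzero, then $g^\star(x_1,\ldots,x_s)\in\F\{X\}[[\hbar]]$ is nonzero.
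\end{lemma}
\begin{proof}
Take $e=1$, and let $\Lambda_{\le r}$ be the part of $\Lambda$ of weight at most $r$. For large $r$, there are linear maps $S_1,\ldots,S_s$ on $\Lambda_{\le r}$ with $g(S_1,\ldots,S_s)\ne0$. For example, identify a subspace with $\F\langle X\rangle/(X)^{\deg g+1}$, use left multiplication there, and extend by zero.

We first express each $S_i$ in the shape of~\eqref{eq:rho}. We have $m_\lambda^\perp h_\lambda=1$, and $m_\lambda^\perp h_\nu=0$ whenever $|\lambda|\ge|\nu|$ and $\lambda\ne\nu$. For $|\nu|\le r$, define recursively
\[
 b_{i,\nu}=S_i(h_\nu)-\sum_{|\lambda|<|\nu|}b_{i,\lambda}\,m_\lambda^\perp h_\nu\ \in\Lambda .
\]
Then $\sum_{|\lambda|\le r}b_{i,\lambda}m_\lambda^\perp$ agrees with $S_i$ on $\Lambda_{\le r}$.

Suppose $g^\star(x_1,\ldots,x_s)=0$. Lemma~\ref{lem:star} gives $g(\rho(x_1),\ldots,\rho(x_s))=0$. The symbols $h'_\nu h''_\lambda x_i$ are independent indeterminates. Specialize each to the coefficient of $m_\nu$ in $b_{i,\lambda}$, or to zero if $|\lambda|>r$. The operator $\rho(x_i)$ becomes the finite sum $\sum_\lambda\hbar^{|\lambda|}b_{i,\lambda}m_\lambda^\perp$, which preserves $\Lambda[\hbar]$. Setting $\hbar=1$ and restricting to $\Lambda_{\le r}$ gives $g(S_1,\ldots,S_s)=0$, a contradiction.
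\end{proof}

\section{Choosing the reset labels}\label{sec:newton}

Throughout this section, $d\ge1$, and the characteristic is zero or greater than $d$.

\subsection{One label}

\begin{lemma}\label{lem:root}
Let $K$ be an $H$-field, and let $Q\in K\{u\}$ be nonconstant of degree at most $d$. There are an $H$-field $L\supseteq K$ and an element $c\in L$ with $Q(c)=0$.
\end{lemma}
\begin{proof}
Replace $Q$ by an irreducible factor. Order $\Theta$ first by weight and then lexicographically. This order is compatible with multiplication, and each element has finitely many predecessors. Let $\theta_0$ be the largest element such that $\theta_0u$ occurs in $Q$, and put
\[
 S=\partial Q/\partial(\theta_0u).
\]
The assumption on the characteristic gives $S\ne0$. Since $S$ has smaller degree than $Q$, it is not divisible by $Q$.

For $\theta\in\Theta\setminus\{1\}$, we claim that
\begin{equation}\label{eq:leader}
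 \theta Q=S\cdot(\theta\theta_0u)+R_\theta,
\end{equation}
where $R_\theta$ involves only symbols $\theta_1u$ with $\theta_1<\theta\theta_0$. Apply the product rule to a monomial of $Q$. If all of $\theta$ acts on one factor $\theta_1u$, it produces $\theta\theta_1u$. This is smaller than $\theta\theta_0u$ unless $\theta_1=\theta_0$, and the terms with $\theta_1=\theta_0$ give the first summand in~\eqref{eq:leader}. In every other term, each factor $\theta_1u$ receives an operator of smaller weight than $\theta$. The resulting symbols have smaller weight than $\theta\theta_0$. This proves the claim.

Let $C=K\{u\}[S^{-1}]$, which is an $H$-ring by Lemma~\ref{lem:localize}. The ideal $I$ generated by all $\theta Q$, for $\theta\in\Theta$, is stable under $H$. Let $C_0\subseteq C$ be generated over $K$ by $S^{-1}$ and the symbols $\theta_1u$ for which $\theta_1$ is not a proper multiple of $\theta_0$. Both $Q$ and $S$ lie in $C_0$.

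Equation~\eqref{eq:leader} is a triangular change of variables. It shows that $C$ is a polynomial ring over $C_0$ in the elements $\theta Q$ with $\theta\ne1$. Consequently $C/I\cong C_0/(Q)$. This is a domain containing $K$, because $Q$ is irreducible and does not divide $S$. Take $L$ to be its fraction field and $c$ to be the class of $u$.
\end{proof}

\subsection{All labels}

Let $\ord$ denote the least exponent of $\hbar$ in a series, with $\ord0=\infty$. We consider series $\Phi$ whose coefficients lie in $K\{u\}$ and have degree at most $d$. Write $\Phi=\Phi_0+\cdots+\Phi_d$ for the decomposition by degree. Since the degree is bounded, substituting a Laurent series for $u$ gives a convergent sum.

\begin{lemma}[Successive cancellation]\label{lem:newton}
Let $K$ be an $H$-field. Suppose $\Phi\in K\{u\}[[\hbar]]$ has degree at most $d$, and $\Phi_{k_0}\ne0$ for some $k_0\ge1$. There are an $H$-field $L\supseteq K$ and a series $\xi\in L((\hbar^{1/d!}))$ such that
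\[
 \Phi(\xi)=0\qquad\text{and}\qquad\ord\xi\ge-\ord\Phi_{k_0}.
\]
\end{lemma}
\begin{proof}
We describe one step, allowing $\Phi$ to have exponents in a discrete group $\Gamma=\frac1q\Z$. Initially $q=1$. If $\Phi_0=0$, the process stops.

\emph{One step.}
Put $v_k=\ord\Phi_k$ and
\[
 \gamma=\max_{1\le k\le d}\frac{v_0-v_k}{k}.
\]
Let $\mu$ be the largest $k$ attaining the maximum. Then
\[
 \hbar^{-v_0}\Phi(\hbar^\gamma u)=Q(u)+\text{terms of positive order},
\]
where $Q\in K\{u\}$ has degree $\mu$ and $Q(0)\ne0$. By Lemma~\ref{lem:root}, extend $K$ so that it contains a zero $c$ of $Q$. Record the term $c\hbar^\gamma$, and replace $\Phi$ by
\[
 \Phi^+(u)=\Phi(c\hbar^\gamma+u).
\]

\emph{Progress.}
Let $r$ be the least degree occurring in $Q(c+u)$, so $1\le r\le\mu$. The series $\hbar^{-v_0}\Phi^+(\hbar^\gamma u)$ equals $Q(c+u)$ plus terms of positive order. Marking the new quantities with a plus sign, we obtain
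\[
 v_0^+>v_0,\qquad v_k^++k\gamma\ge v_0\ \ (1\le k\le d),\qquad v_r^++r\gamma=v_0 .
\]
In particular, $\Phi_r^+\ne0$. If $\Phi_0^+\ne0$, then for $k\ge1$,
\[
 \frac{v_0^+-v_k^+}{k}\le\gamma+\frac{v_0^+-v_0}{k},
\]
with equality at $k=r$. Hence $\gamma^+>\gamma$ and $\mu^+\le r\le\mu$.

\emph{Denominators.}
We always have $\mu\gamma=v_0-v_\mu\in\Gamma$. If $r<\mu$, replace $\Gamma$ by $\frac1\mu\Gamma$. In this case $\mu$ strictly decreases at the next step.

Suppose $r=\mu$. Then $Q(u)=Q_\mu(u-c)$, where $Q_\mu$ is the part of $Q$ of degree $\mu$. The part of degree $\mu-1$ is therefore $-\partial_cQ_\mu$, where
\[
 \partial_c=\sum_{\theta\in\Theta}(\theta c)\,\frac{\partial}{\partial(\theta u)}.
\]
It is nonzero, because
\[
 \partial_c^{\,\mu}Q_\mu=\mu!\,Q_\mu(c)=(-1)^\mu\mu!\,Q(0)\ne0 .
\]
Thus $v_{\mu-1}+(\mu-1)\gamma=v_\mu+\mu\gamma$. It follows that $\gamma=v_{\mu-1}-v_\mu\in\Gamma$, and $\Gamma$ need not change.

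The group is enlarged at most once for each value of $\mu$. All exponents therefore lie in $\frac1{d!}\Z$.

\emph{The limit.}
Let $L$ be the union of the fields constructed, and let $\xi$ be the sum of the recorded terms. If the process stops, then $\Phi(\xi)=0$ for the original $\Phi$. Otherwise both $\gamma$ and $v_0$ increase strictly in a discrete group, so both tend to infinity. The sum then converges. At each step, $v_0$ is the order of the original $\Phi$ evaluated at the partial sum, so again $\Phi(\xi)=0$.

Finally, either $\xi=0$, or its order is the first value of $\gamma$. That value is at least $(v_0-v_{k_0})/k_0\ge-v_{k_0}$, since the original orders are nonnegative.
\end{proof}

\begin{proposition}[An exact solution]\label{prop:solution}
Let $f\in\F\langle X,y\rangle$ be tame, and put $d=\deg_yf$ and $e=d!$. There is an integer $c\ge1$, depending only on $f$, with the following property. For every $g\in\F[\hbar]$, there are an $H$-field $L\supseteq\F\{X\}$ and a series $\xi\in t^{-c}L[[t]]$ such that
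\[
 f^\star(x_1,\ldots,x_s,\xi)=g .
\]
\end{proposition}
\begin{proof}
Let $K$ be the fraction field of $\F\{X\}$, and put
\[
 \Phi=f^\star(x_1,\ldots,x_s,u)-g\ \in K\{u\}[[\hbar]].
\]
The action of $H$ preserves degrees in $u$. By~\eqref{eq:star}, the series $\Phi$ has degree at most $d$.

The polynomial $f(X,y)-f(X,0)$ is nonzero. Apply Lemma~\ref{lem:free} to it, with the variables $X\cup\{u\}$. This gives $\Phi_{k_0}\ne0$ for some $k_0\ge1$, and $\Phi_{k_0}$ does not depend on $g$. Take $c=\max(1,\,e\ord\Phi_{k_0})$, and let $\xi$ be given by Lemma~\ref{lem:newton}.

The substitution $u\mapsto\xi$ commutes with $H$ and is continuous on series of bounded degree. It therefore respects $\star$. Hence $f^\star(x_1,\ldots,x_s,\xi)-g=\Phi(\xi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frei}]
Apply Proposition~\ref{prop:solution} with $g=0$. By Lemma~\ref{lem:star}, the product $\star$ makes $L((t))$ a skew field. The homomorphism $x_i\mapsto x_i$, $y\mapsto\xi$ sends $f$ to zero. Since $L$ contains $\F\{X\}$ as an $H$-subring, Lemma~\ref{lem:free} shows that it is injective on $\F\langle X\rangle$.
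\end{proof}

\section{Finite automata and density in rank}\label{sec:finite}

Let $\F$ be algebraically closed and let $f$ be tame. Keep $d$, $e$ and $c$ from Proposition~\ref{prop:solution}, and let $\sigma$ be the number of words in $f$.

The operators $\rho(a)$ never lower the level. They play the part of the resets in Section~\ref{sec:scalar}. The only advancing transitions come from the factor $t^{-c}$ in $\xi$, which lowers the level by $2c$. We now cut this automaton down to finitely many states.

\subsection{Repeated Jordan blocks}

\begin{lemma}\label{lem:jordan}
For every $k\ge1$ and $\eps>0$, there is an integer $q\ge1$ such that
\[
 \delta\bigl(J_k(\alpha)^{\oplus q}\bigr)\le\eps kq\qquad\text{for all }\alpha\in\F .
\]
\end{lemma}
\begin{proof}
Let $M$ be a large integer, put $\ell=keM$, and choose $r$ as in~\eqref{eq:folner}. Apply Proposition~\ref{prop:solution} with $g=\alpha+\hbar^M$, obtaining $L$ and $\xi$.

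\emph{The states.}
Let $W$ be the quotient of $V_L$ by $t^\ell V_L$ and by all sums of terms of level greater than $er+2\ell$. Both subspaces are invariant under $\rho(L[[t]])$, so this algebra acts on $W$. The space $W$ has the finite $L$-basis
\[
 t^jm_\lambda,\qquad 0\le j<\ell,\qquad 2j+e|\lambda|\le er+2\ell .
\]
Let $T$ denote multiplication by $t$ on $W$. The basis splits into Jordan chains for $T$, one for each partition that occurs. Every such partition has weight at most $r+2\ell$. The number $b$ of chains is therefore at most $2\Pi(r)$.

The chains with $|\lambda|\le r$ have length $\ell$, and their total dimension is $n_1=\ell\,\Pi(r)$. By~\eqref{eq:folner}, the other chains have total dimension $n_2\le n_1/M$.

\emph{The transition matrices.}
Let $T^-$ move one step back along each chain, sending the first vector to zero. Define the following operators on $W$:
\[
 A_i=\rho(x_i),\qquad Z=\rho(t^c\xi),\qquad Y=(T^-)^cZ,\qquad G=\alpha I+T^{eM}.
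\]
Each $A_i$ and $Z$ commutes with $T$. Since $I-T^c(T^-)^c$ has rank at most $cb$, so does $T^cY-Z$.

For a word $w$ with $j$ occurrences of $y$, we claim that
\begin{equation}\label{eq:word}
 \rank\bigl(T^{cj}\,w(A,Y)-w(A,Z)\bigr)\le jcb .
\end{equation}
Use induction on the length of $w$. If its first letter is $x_i$, move $T^{cj}$ past $A_i$. If its first letter is $y$, replace $T^cY$ by $Z$, at a cost of at most $cb$ in rank, and move the remaining factor $T^{c(j-1)}$ past $Z$. This proves~\eqref{eq:word}.

Multiply the equation $f^\star(x_1,\ldots,x_s,\xi)=g$ by $t^{cd}$ and apply $\rho$. By Lemma~\ref{lem:star},
\[
 \sum_w[w]f\;T^{c(d-\deg_yw)}\,w(A,Z)=T^{cd}G .
\]
Together with~\eqref{eq:word}, this shows that $T^{cd}(f(A,Y)-G)$ has rank at most $\sigma dcb$. The kernel of $T^{cd}$ has dimension at most $cdb$. The matrix $G$ has entries in $\F$, so the remark on extension fields in Section~\ref{sec:prelim} gives
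\begin{equation}\label{eq:error}
 \delta(G)\le(\sigma+1)cdb\le2(\sigma+1)cd\,\frac{n_1}{M}.
\end{equation}

\emph{The target.}
On a chain of length $keM$, the operator $T^{eM}$ is similar to $eM$ copies of $J_k(0)$. Thus $G$ is similar to $J_k(\alpha)^{\oplus n_1/k}\oplus G'$, where $G'$ has size $n_2$. Choose $0\le n_3<k$ so that $k$ divides $n_2+n_3$, and put $q=(n_1+n_2+n_3)/k$. Note that $n_3\le n_1/M$.

Append a zero block of size $n_3$, and replace it and $G'$ by copies of $J_k(\alpha)$. By~\eqref{eq:delta} and~\eqref{eq:error},
\[
 \delta\bigl(J_k(\alpha)^{\oplus q}\bigr)\le\delta(G)+n_2+2n_3\le\frac{2(\sigma+1)cd+3}{M}\,kq .
\]
This is at most $\eps kq$ when $M$ is large. None of $c$, $M$, $r$, $q$ depends on $\alpha$.
\end{proof}

\subsection{Arbitrary targets}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Fix an integer $N\ge6/\eps$. The rational canonical form of $B$ is a direct sum of companion matrices of polynomials $\varphi_1\mid\varphi_2\mid\cdots$.

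Consider a companion block of size $\ell>N$. Changing one row makes it a nilpotent Jordan block. Changing at most $\ell/N$ further entries cuts it into nilpotent Jordan blocks of size at most $N$. The total change has rank at most $1+\ell/N\le2\ell/N$. Do this for every such block, and call the resulting matrix $B'$. Then
\[
 \delta(B)\le\delta(B')+2n/N\le\delta(B')+\eps n/3 .
\]

The polynomials $\varphi_i$ of degree at most $N$ all divide the last one among them. Together they have at most $N$ roots. Hence $B'$ has at most $N+1$ distinct eigenvalues, and each of its Jordan blocks has size at most $N$. At most $N(N+1)$ different blocks $J_k(\alpha)$ occur.

For $1\le k\le N$, let $q_k$ be given by Lemma~\ref{lem:jordan} with error $\eps/3$. Divide the copies of each $J_k(\alpha)$ into groups of $q_k$, leaving fewer than $q_k$ copies over. Apply Lemma~\ref{lem:jordan} to the groups and the trivial bound to the remainder. By~\eqref{eq:delta},
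\[
 \delta(B')\le\eps n/3+N(N+1)\max_{k\le N}kq_k .
\]
The last term depends only on $f$ and $\eps$. It is at most $\eps n/3$ for all sufficiently large $n$.
\end{proof}

\begin{corollary}[Makar-Limanov's conjecture over any field]\label{cor:anyfield}
Let $\F$ be any field and let $f$ be tame. The least rank of a value of $f$ on $n\times n$ matrices over $\F$ is $o(n)$. In characteristic zero, this holds for every nonconstant polynomial.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:dense} over the algebraic closure of $\F$, with $B=0$ and one sufficiently large dimension. The entries of the resulting matrices lie in a finite extension of $\F$. Regard the matrices as $\F$-linear maps. This multiplies both the dimension and the rank by the degree of the extension, so their ratio remains at most $\eps$. Direct sums, padded with a zero block of bounded size, give rank at most $2\eps n$ for all large $n$.
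\end{proof}

\paragraph{Closing remark.}
The characteristic was used twice: to obtain $S\ne0$ in Lemma~\ref{lem:root}, and to obtain $\mu!\ne0$ in Lemma~\ref{lem:newton}. The first use cannot simply be dropped. In characteristic $p$, the derivation $h'_1$ annihilates every $p$-th power, so $u^p=x_1$ has no solution in an $H$-field containing $\F\{X\}$. Our methods therefore leave the Freiheitssatz open when $0<p\le\deg_yf$. When every variable of $f$ has degree at least $p$, they prove the rank conjecture only in the case of Theorem~\ref{thm:bounded}.

We also do not know whether the error $o(n)$ in Theorem~\ref{thm:dense} can always be replaced by a constant depending on $f$. The automaton of Section~\ref{sec:scalar} achieves this because its states lie on a line. The general automaton has a growing number of states at each level.

\begin{thebibliography}{99}

\bibitem{AJ26}
V.~Arvind and P.~S.~Joglekar.
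\newblock Factor closure in noncommutative algebraic complexity.
\newblock arXiv preprint, November 2026.

\bibitem{Coh74}
P.~M.~Cohn.
\newblock Progress in free associative algebras.
\newblock \emph{Israel Journal of Mathematics}, 19:109--151, 1974.

\bibitem{GZ98}
A.~Giaquinto and J.~J.~Zhang.
\newblock Bialgebra actions, twists, and universal deformation formulas.
\newblock \emph{Journal of Pure and Applied Algebra}, 128:133--151, 1998.

\bibitem{Hed87}
M.~C.~Hedges.
\newblock The Freiheitssatz for graded algebras.
\newblock \emph{Journal of the London Mathematical Society (2)}, 35:395--405, 1987.

\bibitem{Kol73}
E.~R.~Kolchin.
\newblock \emph{Differential Algebra and Algebraic Groups}.
\newblock Academic Press, 1973.

\bibitem{Kol00}
P.~S.~Kolesnikov.
\newblock The Makar-Limanov algebraically closed skew field.
\newblock \emph{Algebra and Logic}, 39:378--395, 2000.

\bibitem{Mac95}
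I.~G.~Macdonald.
\newblock \emph{Symmetric Functions and Hall Polynomials}, second edition.
\newblock Oxford University Press, 1995.

\bibitem{Mag30}
W.~Magnus.
\newblock \"Uber diskontinuierliche Gruppen mit einer definierenden Relation (Der Freiheitssatz).
\newblock \emph{Journal f\"ur die reine und angewandte Mathematik}, 163:141--165, 1930.

\bibitem{ML85}
L.~Makar-Limanov.
\newblock Algebraically closed skew fields.
\newblock \emph{Journal of Algebra}, 93:117--135, 1985.

\bibitem{MLU11}
L.~Makar-Limanov and U.~Umirbaev.
\newblock The Freiheitssatz for Poisson algebras.
\newblock \emph{Journal of Algebra}, 328:495--503, 2011.

\bibitem{RV25}
L.~H.~Rowen and U.~Vishne.
\newblock Makar-Limanov's problem on values of polynomials on matrices.
\newblock arXiv preprint, 2025.

\end{thebibliography}
\end{document}
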